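# Linear stability and reducibility of quasi-periodic solutions of NLS on flat tori with a multiplicative potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berti and Bolle constructed quasi-periodic solutions of the forced nonlinear Schrödinger equation on $\mathbb T^d$ with a multiplicative potential, a finitely differentiable nonlinearity and a prescribed frequency direction. We construct such solutions on every flat torus and prove that they are linearly stable. For almost every admissible frequency, the linearized equation is also reducible to constant coefficients. The positivity of $-\Delta+V$ is replaced by a condition that is necessary for stability. No non-resonance condition on differences of high eigenvalues is imposed.

## 1. Introduction

Consider
$$
iu_t+Hu=\varepsilon f(\omega t,x,u),\qquad H=-\Delta+V(x),
$$
on a flat torus of dimension $d\ge1$. After a linear change of variables, $x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and $-\Delta e^{ij\cdot x}=Q(j)e^{ij\cdot x}$, where $Q$ is a positive definite quadratic form. The potential $V$ is real, and $f=(\partial_{\operatorname{Re}u}+i\partial_{\operatorname{Im}u})F$ for a real function $F$ on $\mathbb T^\nu\times\mathbb T^d\times\mathbb C$.

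Fix $\gamma>0$ and $\tau\ge1$. The frequency is $\omega=\lambda\alpha$, where $\lambda\in I=[\frac12,\frac32]$ and
$$
\alpha\in\mathcal D=\{\alpha\in[-1,1]^\nu:\ |\alpha\cdot l|\ge\gamma|l|^{-\tau}\ \text{ for all }l\in\mathbb Z^\nu\setminus\{0\}\}.
$$
Quasi-periodic solutions correspond to solutions $u(\varphi,x)$ of
$$
i\omega\cdot\partial_\varphi u+Hu=\varepsilon f(\varphi,x,u).\tag{1.1}
$$
Let $f'$ be the real differential of $f$ in $u$. We write $S(t,\varphi)$ for the propagator of the linearized equation
$$
ih_t+Hh=\varepsilon f'\big(\varphi+\omega t,x,u(\varphi+\omega t,x)\big)h.\tag{1.2}
$$

### Previous results

Berti and Bolle [BB1, Theorem 1.1] treat the square torus, with $H>0$ and $f=f_0(\varphi,x,|u|^2)u+g(\varphi,x)$. For finitely differentiable data and fixed $\alpha$, they solve (1.1) on a set of $(\varepsilon,\lambda)$ of asymptotically full measure. For a constant positive potential, existence for each small $\varepsilon$ and general $F$ was proved on compact homogeneous spaces by Berti, Corsi and Procesi [BCP], and on all flat tori by Berti and Maspero [BM]. These theorems do not address stability.

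For $d\ge2$, Eliasson and Kuksin proved reducibility and linear stability on the square torus in two analytic settings:

- autonomous NLS with a convolution potential that supplies parameters [EK2];
- the linear equation with a small quasi-periodic potential, using all $\nu$ frequencies as parameters [EK1].

See [PP] for the completely resonant NLS. For general smooth time-dependent potentials, the known upper bounds on Sobolev norms grow like $t^\eta$ [Bo1, BM], or more slowly under stronger regularity [FZ, WX].

He, Shi, Shi and Yuan [HSSY] obtained linear stability by the multiscale method in finite dimension. The extension to infinite dimension is listed as open in [HSY]. I know of no earlier linear stability result for (1.1) with a general multiplicative potential and $d\ge2$, even for analytic data.

### Results

We assume only that
$$
\mu+\mu'\ne0\qquad\text{for all }\mu,\mu'\in\operatorname{spec}H.\tag{1.3}
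$$
This holds if $H>0$. For any $V$, it holds for $V+\text{const}$ outside a discrete set of constants.

**Theorem 1.** *Let $r\ge\nu+d+2$ be an integer. There are $q\in\mathbb N$ and $a>0$, depending only on $d,\nu,\tau,r$, with the following property. Let $V,F\in C^q$ and assume (1.3). For every sufficiently small $\varepsilon_0>0$ there are a closed set $\mathcal C\subset[0,\varepsilon_0]\times I\times\mathcal D$ and a $C^2$ map*
$$
u:[0,\varepsilon_0]\times I\times[-1,1]^\nu\to H^r(\mathbb T^{\nu+d}),\qquad u|_{\varepsilon=0}=0,\qquad\|u\|_{H^r}\le C\varepsilon_0^a,
$$
*such that the following hold, with $C$ independent of $\varepsilon_0$.*

**(a) Existence.** *On $\mathcal C$, the function $u$ solves (1.1). For every $\varepsilon\in[0,\varepsilon_0]$ and $\alpha\in\mathcal D$, the section $\mathcal C_{\varepsilon,\alpha}\subset I$ has measure at least $1-C\varepsilon_0^a$.*

**(b) Stability in $L^2$.** *At every point of $\mathcal C$, $\ \sup_{t,\varphi}\|S(t,\varphi)\|_{L^2\to L^2}\le1+C\varepsilon_0^a$.*

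**(c) Stability in $H^r$.** *For every $\varepsilon$, every $\alpha\in\mathcal D$ and almost every $\lambda\in\mathcal C_{\varepsilon,\alpha}$,*
$$
\sup_{t\in\mathbb R,\ \varphi\in\mathbb T^\nu}\|S(t,\varphi)\|_{H^r\to H^r}<\infty .
$$

**(d) Reducibility.** *For every $\varepsilon$ and almost every $(\lambda,\alpha)$ with $(\varepsilon,\lambda,\alpha)\in\mathcal C$, there is a strongly continuous family of real-linear symplectic isomorphisms $\Psi(\varphi):\ell^2(\mathbb N)\to L^2(\mathbb T^d)$ such that $h=\Psi(\varphi+\omega t)z$ transforms (1.2) into $\dot z_n=i\Omega_nz_n$, with real constants $\Omega_n$. In particular, all $L^2$ solutions of (1.2) are almost periodic.*

**(e) Smoothness.** *If $V,F\in C^\infty$, then $u\in C^\infty(\mathbb T^{\nu+d})$, and (c) holds for all Sobolev indices $\ge0$ with the same $\varepsilon_0$ and $\mathcal C$.*

Parts (a) and (e) contain the theorem of [BB1]. The new assertions are (b), (c), (d) and the replacement of positivity by (1.3). Section 6 shows that the theorem fails for every $V$ violating (1.3).

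Parts (b) and (c) use only the single parameter $\lambda$. Part (d) has content when $\mathcal D$ has positive measure, for example when $\tau>\nu-1$ and $\gamma$ is small. The bound in (c) depends on the parameters, and $\Psi$ is not claimed to be close to a constant map.

The proof also gives a linear result in which, for Diophantine directions, only a null set is excluded.

**Theorem 2.** *Let $r$ be as above, and let $V(x)$ and $V_1(\varphi,x)$ be real $C^q$ functions, with $q=q(d,\nu,\tau,r)$. Condition (1.3) is not assumed. For all small $\varepsilon$, consider*
$$
iv_t-\Delta v+V(x)v+\varepsilon V_1(\lambda\alpha t,x)v=0 .
$$
*For every $\alpha\in\mathcal D$ and almost every $\lambda\in I$, its propagator is bounded on $H^r$ uniformly in time. For almost every $(\lambda,\alpha)\in I\times\mathcal D$, its Floquet operator has pure point spectrum and the equation is reducible as in (d).*

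### Method

Section 2 proves a Green's function estimate for Hermitian Floquet operators that needs no exclusion of parameters. It follows the multiscale analysis of Bourgain [Bo2] and Berti–Bolle [BB1], with a counting argument that goes back to Eliasson [E].

Sections 3 and 4 apply this estimate on $\mathbb T^d$ and $\mathbb T^{2d}$. They construct $u$ together with a conjugacy of (1.2) to a unitary, still time-dependent, flow. Keeping the Hermitian part in the normal form is the idea used in [HSSY], and a related splitting appears in [BB2]. Eigenvalue variation in $1/\lambda$ comes from [BB1].

Section 5 contains the main new step. A convexity inequality shows that the time averages of a parameter derivative of the Floquet operator converge for almost every parameter. The limits are exact conserved quantities that control Sobolev norms.

### Notation

We put $b=\nu+2d$ and $\xi=1/\lambda\in[\frac23,2]$. On a lattice, $|k|$ is the sup norm, $\langle k\rangle=1+|k|$, $\Lambda(k,R)=\{k':|k'-k|\le R\}$, and $e_k$ is the standard basis. We write $X_\Lambda$ for the restriction of a matrix to $\Lambda$, and $\|\cdot\|$ for the $\ell^2$ or operator norm. Set
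$$
|X|_s=\sum_n\langle n\rangle^s\sup_k|X_{k+n,k}|.
$$
We use the following elementary facts.

- $|X|_0$ bounds the norm of $X$ on $\ell^1$ and $\ell^2$, and $|X|_s$ bounds its norm on $\ell^2$ with weight $\langle k\rangle^s$.
- The entries with $|k-k'|>N$ form a matrix of $|\cdot|_0$-norm at most $N^{-s}|X|_s$.
- $|XY|_s\le C_s(|X|_s|Y|_0+|X|_0|Y|_s)$.

The exponents $c,c_0,c_1,p,\chi_0,\chi,s_*$ below depend only on $d,\nu,\tau$. Constants $C$ may depend on the data, but not on the scales or on $\varepsilon_0$. Except in the proof of (e), only finitely many regularity indices occur, and $q$ is taken large compared with all of them.

## 2. Green's functions

In this section the sites are $k=(l,j)\in\mathbb Z^\nu\times\mathbb Z^{d'}$ with $d'\in\{d,2d\}$. If $d'=2d$, then $Q$ stands for $Q\oplus Q$. Let
$$
K=D+W,\qquad D=\operatorname{diag}(D_k),\quad D_k=-\alpha\cdot l+\xi Q(j),\qquad W=\mathsf V+A.
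$$
Here $|\alpha|\le1$, the matrix $\mathsf V$ is Hermitian and acts on $j$ only, and $A$ is Hermitian and commutes with translations in $l$. Call $\alpha$ *$R$-Diophantine* if $|\alpha\cdot l|\ge\frac\gamma2|l|^{-\tau}$ for $0<|l|\le R$.

**Proposition 3.** *There are $\chi,s_*\ge1$ such that for every $M\ge1$ there is $\varepsilon_*>0$ with the following property. Suppose that $|\mathsf V|_{s_*}+|A|_{s_*}\le M$, that $|A|_0\le\varepsilon_*$, and that $\alpha$ is $R$-Diophantine, $R\ge1$. Let $\Lambda\supset\Lambda(k,R)$ be any set of sites, let $z\in\mathbb C\setminus\operatorname{spec}K_\Lambda$, and put $G=(K_\Lambda-z)^{-1}$. Then for $s\ge s_*$,*
$$
\|1_{\Lambda(k,R)^c}Ge_k\|\le C_s(1+|W|_s)\,R^{-s/\chi}\,\|G\|^2.\tag{2.1}
$$
*The constants $\varepsilon_*$ and $C_s$ depend only on $M,Q,d,\nu,\gamma,\tau$ and, for $C_s$, on $s$.*

We use the following result, due to Bourgain for the square torus and to Berti and Maspero in general [BM, §2.1].

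> Let $\Gamma\ge2$. A sequence of distinct points $j_0,\dots,j_L\in\mathbb Z^{d'}$ with $|j_{n+1}-j_n|\le\Gamma$ and $|Q(j_{n+1})-Q(j_n)|\le\Gamma$ has length $L\le C(Q)\Gamma^{C(d')}$.

This bounds the diameter, and hence the cardinality, of any set connected by such steps. So there is an integer $c_0$ such that, for large $N$,
$$
\text{a subset of }\mathbb Z^{d'}\text{ connected by such steps with }\Gamma=N^3\text{ has at most }N^{c_0}\text{ points.}\tag{2.2}
$$

*Proof of Proposition 3.* Put
$$
c_1=c_0+b+1,\quad\chi_0=c_1+3,\quad p=\tau\chi_0,\quad\chi=2\chi_0,\quad s_*=2\chi(p+b).
$$
Throughout, $N\ge N_1$ is an integer and $N_1$ is a large constant.

Let $g=Ge_k$, extended by zero. If $\Omega\subset\Lambda$ is finite and contains $k$, then $(K_\Lambda-z)1_\Omega g=e_k+1_\Lambda[W,1_\Omega]g$. Therefore
$$
\|1_{\Omega^c}g\|\le\|G\|\,\|[W,1_\Omega]g\|.\tag{2.3}
$$
Taking $\Omega=\{k\}$ proves (2.1) for $R\le N_1^{\chi_0}$.

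Given $z$, call a site $y$ *$N$-good* if some $w$ supported in $\Lambda(y,N)$ satisfies
$$
\|w\|_{\ell^1}\le N^{p+b},\qquad\|(K-\bar z)w-e_y\|_{\ell^1}\le\tfrac12.
$$
Otherwise call $y$ *$N$-bad*. If $|D_y-z|\ge2M$, then $y$ is good: take $w=e_y/(D_y-\bar z)$. Consider two statements, each for all $z\in\mathbb C$.

- $(\mathrm H_N)$: every $y$ with $\operatorname{dist}(z,\operatorname{spec}K_{\Lambda(y,N)})\ge N^{-p}$ is $N$-good.
- $(\mathrm C_N)$: every set of $N$-bad sites connected by steps of length $\le10N^2$ has fewer than $N^{c_1}$ points.

**Step 1. $(\mathrm C_N)$ implies (2.1) for $N^{\chi_0}\le R<(N+1)^{\chi_0}$.**

Let $\mathcal K$ be the component of $k$ in $\{k\}\cup\{N\text{-bad sites}\}$, for steps of length $\le10N^2$. Then $\mathcal K\subset\Lambda(k,10N^{c_1+2})$, so the $11N^2$-neighbourhood of $\mathcal K$ lies in $\Lambda(k,R)$.

If $N<\operatorname{dist}(y,\mathcal K)\le10N^2$, then $y$ is good and $(K-z)g=0$ on $\Lambda(y,N)$. Pairing this equation with $w$ gives
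$$
|g(y)|\le\tfrac12\max_{\Lambda(y,2N)}|g|+N^{p+b-s}|W|_s\|G\|.
$$
Starting in the layer $4N^2\le\operatorname{dist}(y,\mathcal K)\le6N^2$, we can iterate this inequality $N$ times. On the layer we obtain
$$
|g|\le\big(2^{-N}+2N^{p+b-s}|W|_s\big)\|G\|.
$$
Let $\Omega=\{y:\operatorname{dist}(y,\mathcal K)\le5N^2\}$. Values of $g$ outside the layer enter $[W,1_\Omega]g$ only through entries of $W$ at distance greater than $N^2$ from the diagonal. The layer has at most $CN^{b\chi_0}$ sites. Hence
$$
\|[W,1_\Omega]g\|\le C_s(1+|W|_s)N^{p+b+b\chi_0-s}\|G\|\le C_s(1+|W|_s)N^{-s/2}\|G\|.
$$
Now (2.3) gives (2.1).

**Step 2. If $\alpha$ is $N^{\chi_0}$-Diophantine, then $(\mathrm H_N)$ implies $(\mathrm C_N)$.**

Otherwise there is a connected set $\mathcal S$ of exactly $N^{c_1}$ bad sites. Its diameter is at most $10N^{\chi_0-1}$. Since $|D_y-z|<2M$ on $\mathcal S$, neighbouring sites satisfy $\xi|Q(j)-Q(j')|\le4M+10\nu N^2$. By (2.2), $j$ takes at most $N^{c_0}$ values on $\mathcal S$.

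Fix $j$. By $(\mathrm H_N)$ and translation in $l$, if $(l,j)\in\mathcal S$ then $z+\alpha\cdot l$ is within $N^{-p}$ of an eigenvalue of $K_{\Lambda((0,j),N)}$. Two different values $l,l'$ cannot use the same eigenvalue, because
$$
|\alpha\cdot(l-l')|\ge\tfrac\gamma2\,10^{-\tau}N^{\tau-p}>2N^{-p}.
$$
Thus $\#\mathcal S\le N^{c_0}(2N+1)^b<N^{c_1}$, a contradiction.

**Step 3. Estimate (2.1) at radius $N/2$ implies $(\mathrm H_N)$.**

Assume only that $\operatorname{dist}(z,\operatorname{spec}K_{\Lambda(y,N)})\ge\frac12N^{-p}$, and let $w=(K_{\Lambda(y,N)}-\bar z)^{-1}e_y$. Then $(K-\bar z)w-e_y=1_{\Lambda(y,N)^c}Ww$. Split $w$ at distance $N/2$ from $y$ and use (2.1) with $s=s_*$. This gives
$$
\|w\|_{\ell^1}\le N^{p+b},\qquad\|(K-\bar z)w-e_y\|_{\ell^1}\le CN^{b+2p-s_*/\chi}+CN^{p+b-s_*}\le\tfrac14.\tag{2.4}
$$

**Step 4. Induction.**

First let $A=0$. Then $K$ acts separately on each fibre $\{l\}\times\mathbb Z^{d'}$. Within a fibre, $(\mathrm C_N)$ follows from (2.2) alone. Step 1, performed in the fibre of $k$, gives (2.1) at all radii. So (2.4) holds for $D+\mathsf V$ and all $N\ge N_1$.

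Put $N_2=2N_1^{\chi_0}$ and $\varepsilon_*=\frac14N_2^{-p-b}$. For $N\le N_2$, adding $A$ moves eigenvalues by less than $\frac12N^{-p}$, and $\|Aw\|_{\ell^1}\le\frac14$. Hence $K$ satisfies $(\mathrm H_N)$ for $N_1\le N\le N_2$.

If $N_2<N\le R$, then $N'=\lfloor(N/2)^{1/\chi_0}\rfloor$ lies in $[N_1,N)$. By Steps 2, 1 and 3, $(\mathrm H_{N'})$ implies $(\mathrm H_N)$. So $(\mathrm H_N)$ holds for $N_1\le N\le R$. Steps 2 and 1 with $N=\lfloor R^{1/\chi_0}\rfloor$ finish the proof. ∎

**Corollary 4.** *Let $\mathsf V,A$ be as in Proposition 3 and let $\alpha\in\mathcal D$. For all $\rho\ge0$ and $\eta\in(0,1)$ there is $s=s(\rho,\eta,d,\nu,\tau)$ such that $|W|_s<\infty$ implies $|e^{itK}|_\rho\le C\langle t\rangle^\eta$ for all $t$.*

*Proof.* Let $z=E+iy$ with $0<y\le1$, and put $G=(K-z)^{-1}$, $G_0=(D-z)^{-1}$. By (2.1),
$$
|G_{k'k}|\le Cy^{-2}\langle k'-k\rangle^{-s/\chi}.
$$
The entries of $W-WGW$ obey the same bound. Moreover,
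$$
G-G_0=-G_0(W-WGW)G_0,\qquad\int_{\mathbb R}\frac{dE}{|D_k-z||D_{k'}-z|}\le\frac\pi y .
$$
For $t>0$, Fourier inversion gives
$$
(e^{-itK}-e^{-itD})_{k'k}=\frac{e^{ty}}{2\pi i}\int_{\mathbb R}e^{-itE}(G-G_0)_{k'k}\,dE.
$$
Choose $y=1/\langle t\rangle$, and take adjoints for the other sign of $t$. We get $|(e^{itK})_{k'k}|\le C\langle t\rangle^3\langle k'-k\rangle^{-s/\chi}$. The entries are also bounded by $1$, so they are bounded by $C\langle t\rangle^\eta\langle k'-k\rangle^{-\eta s/(3\chi)}$. Take $s$ large. ∎

## 3. The homological equations

Write $\varepsilon=\varepsilon_0\theta$. The parameter is
$$
\zeta=(\theta,\xi,\alpha)\in\mathcal P=[0,1]\times[\tfrac23,2]\times[-1,1]^\nu.
$$
For a relatively open set $O\subset\mathcal P$ and a family of matrices with $C^2$ entries, put
$$
\|X\|_{s,O}=\max_{|m|\le2}\sup_O|\partial_\zeta^mX|_s,\qquad\|X\|_s=\|X\|_{s,\mathcal P}.
$$

### 3.1. An approximate inverse

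A *positive family* is a family of matrices of the type in Section 2, of the form
$$
\mathsf K(\zeta)=\pm\alpha\cdot l+\xi\big(Q(j)+\mathsf V\big)+\mathsf A(\zeta).
$$
We require that $\mathsf V$ is independent of $\zeta$ and that $Q+\mathsf V\ge\mu_0>0$. We also require $\|\mathsf A\|_{s_*}$ to be so small that Proposition 3 applies and $\partial_\xi\mathsf K\ge\mu_0/2$. Put $\delta_N=N^{-2b-\tau-4}$.

**Lemma 5.** *For a positive family and large $N$, there is a closed set $\mathcal G\subset\mathcal P$ whose complement meets every $\xi$-line in measure at most $C/N$, with the following property. On the $2\delta_N$-neighbourhood $O$ of $\mathcal G\cap\{\alpha\in\mathcal D\}$ there is a matrix $\mathsf G(\zeta)$, vanishing at distance greater than $N$ from the diagonal, such that*
$$
\|\langle j\rangle^2\mathsf G\|_{0,O}\le CN^c,\qquad\|\mathsf K\mathsf G-1_{|l|\le N}\|_{0,O}\le C_sN^{c-s/\chi}\quad(s\ge s_*).
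$$
*The constant $C$ and the threshold for $N$ do not depend on $\mathsf A$. The constant $C_s$ depends on $\mathsf A$ only through a bound for $\|\mathsf A\|_s$.*

*Proof.* Let $\mathcal G$ be the set where
$$
\operatorname{dist}(0,\operatorname{spec}\mathsf K_{\Lambda(y,N)})\ge N^{-2b-1}\qquad\text{for all }|y|\le2N.
$$
At most $CN^{2b}$ eigenvalues are involved, and each increases in $\xi$ at rate at least $\mu_0/2$. This proves the measure bound.

On $O$, the vector $\alpha$ is $N$-Diophantine. Let $y=(l,j)$ with $|l|\le N$, and put $G_y=\mathsf K_{\Lambda(y,N)}^{-1}$ and $m_y=N^2+|j|^2$. If $|j|\le2N$, then $\|\partial_\zeta\mathsf K_{\Lambda(y,N)}\|\le CN^2$, so $\|G_y\|\le2N^{2b+1}$ on $O$. If $|j|>2N$, then $\mathsf K_{\Lambda(y,N)}\ge|j|^2/C$. In both cases $\|m_yG_y\|\le CN^{2b+3}$.

Define the column $y$ of $\mathsf G$ to be $G_ye_y$ if $|l|\le N$, and zero otherwise.

A derivative of order at most two of $m_yG_ye_y$ is a sum of products of at most five factors applied to $e_y$. Each factor $Z$ is either $m_yG_y$, or $m_y^{-1}$ times a derivative of $\mathsf K_{\Lambda(y,N)}$. For $k\in\Lambda(y,N/2)$,
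$$
\|Z\|\le CN^{2b+3},\qquad\|1_{\Lambda(k,N/10)^c}Ze_k\|\le C_sN^{4b+6-s/\chi}.
$$
For the first type this is Proposition 3. A factor of the second type is a bounded diagonal matrix plus a matrix of bounded $|\cdot|_s$-norm.

Truncate after each factor. Since five steps of length $N/10$ stay in $\Lambda(y,N/2)$, each product has norm at most $CN^c$, and norm at most $C_sN^{c-s/\chi}$ outside $\Lambda(y,N/2)$. These bounds are uniform in $y$.

Write $\mathsf G=\mathsf G'+\mathsf G''$, where $\mathsf G'$ contains the entries within distance $N/2$ of the diagonal. After increasing $c$, we obtain the first claimed bound and $\|\mathsf G''\|_{0,O}\le C_sN^{c-s/\chi}$.

Let $\mathsf W=\xi\mathsf V+\mathsf A$. The matrix $\mathsf K\mathsf G-1_{|l|\le N}$ is the part of $\mathsf W\mathsf G$ at distance greater than $N$ from the diagonal. Its norm is therefore at most
$$
C\|\mathsf W\|_0\|\mathsf G''\|_{0,O}+C_sN^{-s}\|\mathsf W\|_s\|\mathsf G'\|_{0,O}.
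$$
This proves the second bound. ∎

### 3.2. Operators and the normal form

For a function on $\mathbb T^{\nu+d}$ put $|u|_s=\sum\langle k\rangle^s|u_k|$.

An *operator* now means a family $X(\varphi)$ of real-linear maps of $L^2(\mathbb T^d;\mathbb C)$. It splits uniquely as $Xh=X_1h+X_2\bar h$, with $X_1,X_2$ complex-linear. We call the two summands its linear and antilinear parts. We regard $X_1,X_2$ as matrices on $\mathbb Z^{\nu+d}$ and put $|X|_s=|X_1|_s+|X_2|_s$. The norms $\|\cdot\|_{s,O}$ and the product estimate extend to functions and operators.

The transpose for the real scalar product is denoted by $X^\top$; it has the same norms as $X$. Call $X$ *Hamiltonian* if $X^\top i+iX=0$. Then $\Phi=e^X$ is symplectic, that is, $\Phi^\top i\Phi=i$, and $\Phi^{-1}=-i\Phi^\top i$.

A linear or antilinear operator has an integral kernel $X(\varphi,x,x')$, acting on $h(x')$ or on $\bar h(x')$. In terms of its Fourier coefficients,
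$$
|X|_s=\sum_{l,n}\langle(l,n)\rangle^s\sup_{j+j'=n}|X_{l,j,j'}|.
$$
For $s=0$ this norm is invariant under translations of $\mathbb Z^{\nu+2d}$. Hence a matrix $\mathsf G$ on $\mathbb Z^{\nu+2d}$ acts on kernels, with $|\mathsf GX|_0\le|\mathsf G|_0|X|_0$.

Let $\mu_*$ be the least eigenvalue of $H$ with $\mu_*+\min\operatorname{spec}H>0$. For an eigenvalue $\mu<\mu_*$, let $\Pi_\mu$ be its spectral projection. Let $\Pi_{\mu_*}$ be the spectral projection of $[\mu_*,\infty)$. If $H>0$, there is only one projection, the identity.

These finitely many projections commute with complex conjugation. They have finite $|\cdot|_s$-norm for $s\le q-d$, since the eigenfunctions of $H$ lie in $H^q$. For a symmetric operator $P$ with linear part $P_1$, define
$$
[P]=\sum_\mu\Pi_\mu P_1\Pi_\mu .
$$
This operator is complex-linear and Hermitian. Finally, put $K_0=i\alpha\cdot\partial_\varphi+\xi H$.

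**Lemma 6.** *Assume (1.3). Let $A=[A]$ be symmetric with $\|A\|_{s_*}$ small, let $K=K_0+A$, and let $N$ be large. There are sets $\mathcal G$ and $O$ as in Lemma 5 with the following property.*

*Let a function $g$ and a symmetric operator $B$ with $[B]=0$ be given on an open subset of $O$. Then there are a function $v$ and a Hamiltonian operator $X$, depending linearly on $g$ and $B$ respectively at each $\zeta$, such that for all $\sigma\ge0$ and $s\ge s_*$,*
$$
\begin{aligned}
\|v\|_\sigma&\le C_\sigma N^{\sigma+c}\|g\|_0,\\
\|X\|_\sigma+\|K_0X+X^\top K_0\|_\sigma&\le C_\sigma N^{\sigma+c}\|B\|_0,\\
\|Kv-g\|_0&\le C_sN^{c-s/\chi}\|g\|_0+CN^{-\sigma}\|g\|_\sigma,\\
\|KX+X^\top K-B\|_0&\le C_sN^{c-s/\chi}\|B\|_0+CN^{-\sigma}\|B\|_\sigma .
\end{aligned}
$$
*All norms are taken on that subset. Only $C_s$ depends on $A$, through a bound for $\|A\|_s$.*

*Proof.* We treat three kinds of block equation.

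1. The equation $Kv=\Pi_\mu g$, with $v=\Pi_\mu v$.
2. The equation $KX+XK=\Pi_\mu B^{\rm anti}\Pi_{\mu'}$, with $X=\Pi_\mu X\Pi_{\mu'}$ antilinear. On kernels, the left side is given by
$$i\alpha\cdot\partial_\varphi+(\xi H+A)_x+(\xi H+A)_{x'}.$$
3. The equation $KX-XK=\Pi_\mu B^{\rm lin}\Pi_{\mu'}$ for $\mu>\mu'$, with $X=\Pi_\mu X\Pi_{\mu'}$ linear. On kernels, the left side is given by
$$i\alpha\cdot\partial_\varphi+(\xi H+A)_x-(\xi H+\bar A)_{x'}.$$

Each has the form $\mathsf Sw=\mathsf Pw_0$. Here $\mathsf P$ is $\Pi_\mu$ or $\Pi_\mu\otimes\Pi_{\mu'}$, and $w\in\operatorname{ran}\mathsf P$. We claim that there is a positive family $\mathsf K$ that commutes with $\mathsf P$ and equals $\pm\mathsf S$ on $\operatorname{ran}\mathsf P$.

Put $H_\mu^+=\max(H,\mu)$ and, for $\mu<\mu_*$, put $H_\mu^-=H_\mu^+-2\mu$. Then
$$
H_\mu^\pm\ge\pm\mu,\qquad H_\mu^\pm=\pm H\ \text{ on }\operatorname{ran}\Pi_\mu.
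$$
Both differ from $H$ by a linear combination of the projections. We make the following replacements.

- In case 1 with $\mu>0$, replace $H$ by $H^+_\mu$. If $\mu<0$, change the overall sign and replace $-H$ by $H_\mu^-$.
- In case 2 with $\mu+\mu'>0$, use $H_\mu^+$ and $H_{\mu'}^+$. If $\mu+\mu'<0$, then $\mu,\mu'<\mu_*$; change the overall sign and use $H_\mu^-$ and $H_{\mu'}^-$.
- In case 3, replace $H_x$ by $H_\mu^+$ and $-H_{x'}$ by $H_{\mu'}^-$.

The resulting lower bounds are $|\mu|$, $|\mu+\mu'|$ and $\mu-\mu'$. They are positive by (1.3), which proves the claim.

Apply Lemma 5 to these finitely many families and intersect the sets $\mathcal G$. Let $w_0^N$ be the truncation of $w_0$ to $|l|,|j|\le N$ in case 1, and to $|l|,|j+j'|\le N$ in cases 2 and 3. Put $w=\pm\mathsf P\mathsf Gw_0^N$. Then
$$
\mathsf Sw-\mathsf Pw_0=\mathsf P(\mathsf K\mathsf G-1_{|l|\le N})w_0^N+\mathsf P(w_0^N-w_0),
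$$
which gives the error bounds for each block.

The support of $\mathsf Gw_0^N$ satisfies the same truncation conditions with $3N$ in place of $N$. The weight $\langle j\rangle^2$ in Lemma 5 absorbs $H_x$ and $H_{x'}$, and $K_0$ commutes with the projections. This gives the first two bounds for each block, after increasing $c$.

Let $v$, $X'$ and $X''$ be the sums of the solutions in cases 1, 2 and 3. Set
$$
X=\tfrac12(X'+X'^\top)+X''-X''^\top.
$$
Its antilinear part is symmetric and its linear part is skew-Hermitian, so $X$ is Hamiltonian. With $E'=KX'+X'K$ and $E''=KX''-X''K$, we have
$$
KX+X^\top K=\tfrac12(E'+E'^\top)+E''+E''^\top,
$$
and likewise for $K_0$. Since $B$ is symmetric and $[B]=0$, the lemma follows. ∎

## 4. Existence and conjugacy to a unitary flow

Equation (1.1) is $\mathcal F(u):=K_0u-\varepsilon\xi f(u)=0$. Its linearization $\mathcal L(u)=K_0-\varepsilon\xi f'(u)$ is symmetric, because $f'$ is the Hessian of $F$.

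**Proposition 7.** *Assume (1.3) and fix $s_1\ge s_*$. There are $q$ and $a>0$, depending on $d,\nu,\tau,s_1$, such that for $C^q$ data and small $\varepsilon_0$ the following holds. There are a function $u$, a symplectic operator $\Phi$ and a complex-linear Hermitian operator $A$, all defined on $\mathcal P$, with $u|_{\theta=0}=0$ and*
$$
\|u\|_{s_1}+\|\Phi-1\|_{s_1}+\|A\|_{s_1}\le C\varepsilon_0^a .
$$
*They satisfy*
$$
\mathcal F(u)=0,\qquad\Phi^\top\mathcal L(u)\Phi=K_0+A
$$
*on a closed set $\mathcal C\subset\{\alpha\in\mathcal D\}$. The complement of $\mathcal C$ meets each $\xi$-line with $\alpha\in\mathcal D$ in measure at most $C\varepsilon_0^a$. For $C^\infty$ data, all the norms $\|u\|_s,\|\Phi\|_s,\|A\|_s$ are finite.*

*Proof.* All regularity indices chosen below are integers. For functions on $\mathbb T^{\nu+d}$ we have $\|g\|_{C^\sigma}\le C|g|_\sigma\le C'\|g\|_{C^{\sigma+b}}$. The standard composition estimates in $C^\sigma$ therefore give, for $\|u\|_b,\|h\|_b\le1$,
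$$
\begin{aligned}
\|f(u)\|_\sigma+\|f'(u)\|_\sigma&\le C_\sigma(1+\|u\|_{\sigma+b}),\\
\|f'(u+h)-f'(u)\|_\sigma&\le C_\sigma(\|h\|_{\sigma+b}+\|u\|_{\sigma+b}\|h\|_b),\\
\|f(u+h)-f(u)-f'(u)h\|_0&\le C\|h\|_b^2 .
\end{aligned}\tag{4.1}
$$

**Set-up.** Let $\beta$ be a large even integer, fixed below, and put
$$
\kappa=1+\frac1{16\chi},\qquad N_0=\varepsilon_0^{-1/(3\beta)},\qquad N_{n+1}=N_n^\kappa .
$$
Start from $u_0=0$, $\Phi_0=1$, $\mathcal C_0=\{\alpha\in\mathcal D\}$ and $O_0=\mathcal P$. Given $u_n$ and a symplectic $\Phi_n$ on $\mathcal P$, define
$$
\Phi_n^\top\mathcal L(u_n)\Phi_n=K_0+P_n,\qquad A_n=[P_n],\qquad B_n=P_n-A_n,
$$
$$
\eta_n=\|\mathcal F(u_n)\|_{0,O_n}^{1/2}+\|B_n\|_{0,O_n},\qquad M_n(\sigma)=\|u_n\|_{\sigma+b}+\|\Phi_n\|_{\sigma+b}+\|P_n\|_\sigma .
$$
We prove by induction that
$$
\eta_n\le N_n^{-\beta},\qquad\|u_n\|_{\beta/2+b}+\|\Phi_n-1\|_{\beta/2+b}+\|P_n\|_{\beta/2}\le N_0^{-1/2}.\tag{4.2}
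$$
This holds for $n=0$, since $\eta_0\le C\varepsilon_0^{1/2}$ and $\|P_0\|_{\beta/2}\le C\varepsilon_0$.

**The step.** Apply Lemma 6 with $N=N_n$ and $K=K_0+A_n$. Put $\mathcal C_{n+1}=\mathcal C_n\cap\mathcal G$, and let $O_{n+1}$ be the $\delta_N$-neighbourhood of $\mathcal C_{n+1}$.

The $2\delta_N$-neighbourhood of $\mathcal C_{n+1}$ lies in $O_n\cap O$. On it, solve the equations of Lemma 6 with
$$
g=-\Phi_n^\top\mathcal F(u_n),\qquad B=-B_n.
$$
Multiply the solutions by a cutoff in $\zeta$ that is supported in this neighbourhood, equals $1$ on $O_{n+1}$, and has $C^2$ norm at most $C\delta_N^{-2}$. We obtain $v$ and $X$ on all of $\mathcal P$. Put $Y=K_0X+X^\top K_0$. Increasing $c$ for the last time, we have
$$
\|v\|_{\sigma+b}\le C_\sigma N^{\sigma+c}\eta_n^2,\qquad\|X\|_{\sigma+b}+\|Y\|_{\sigma+b}\le C_\sigma N^{\sigma+c}\eta_n .\tag{4.3}
$$
The exponent $c$ does not depend on $\beta$. We fix $\beta\ge\max\{2s_1,\ 8\chi(2c+1)\}$.

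Set $h=\Phi_nv$, $u_{n+1}=u_n+h$ and $\Phi_{n+1}=\Phi_ne^X$. Then
$$
P_{n+1}=e^{X^\top}P'e^X+\int_0^1e^{tX^\top}Ye^{tX}dt,\qquad P'=P_n-\varepsilon\xi\,\Phi_n^\top\big(f'(u_{n+1})-f'(u_n)\big)\Phi_n .\tag{4.4}
$$

**High norms.** By (4.1)–(4.4) and the product estimate,
$$
\|u_{n+1}-u_n\|_{\sigma+b}+\|\Phi_{n+1}-\Phi_n\|_{\sigma+b}+\|P_{n+1}-P_n\|_\sigma\le C_\sigma N_n^c\eta_n\big(N_n^\sigma+M_n(\sigma)\big).\tag{4.5}
$$
Since $N_k^c\eta_k\le N_k^{-1}$ for $k\le n$, the discrete Gronwall inequality gives, for $m\le n+1$,
$$
M_m(\sigma)\le C_\sigma\Big(1+\sum_{k<m}N_k^{\sigma+c}\eta_k\Big)\le C'_\sigma N_m^{\sigma/\kappa}.\tag{4.6}
$$
For $\sigma=\beta/2$ the sum is bounded. So the increment (4.5) at step $k$ is at most $C/N_k$. Summing proves the second part of (4.2) at step $n+1$.

**The new errors.** On $O_{n+1}$ the cutoff equals $1$. We have
$$
\mathcal F(u_{n+1})=(\Phi_n^\top)^{-1}\big(Kv-g+B_nv\big)-\varepsilon\xi\big(f(u_n+h)-f(u_n)-f'(u_n)h\big).
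$$
Also, (4.4) gives
$$
P_{n+1}=A_n+(B_n+KX+X^\top K)+O(N^{2c}\eta_n^2)
$$
in the norm $\|\cdot\|_{0,O_{n+1}}$. The remainder consists of terms containing $P'-P_n$, the terms $B_nX+X^\top B_n$, and terms at least quadratic in $(X,Y)$.

By (4.1), $\|g\|_\sigma+\|B_n\|_\sigma\le C_\sigma M_n(\sigma)$. Lemma 6 with $s=\beta/2$ now yields
$$
\begin{aligned}
\|\mathcal F(u_{n+1})\|_{0,O_{n+1}}&\le CN^{2c}\big(\eta_n+N^{-\beta/(2\chi)}\big)\eta_n^2+C_\sigma N^{-\sigma}M_n(\sigma),\\
\|B_{n+1}\|_{0,O_{n+1}}&\le CN^{2c}\big(\eta_n+N^{-\beta/(2\chi)}\big)\eta_n+C_\sigma N^{-\sigma}M_n(\sigma).
\end{aligned}
$$
Using (4.2) and (4.6), we get
$$
\eta_{n+1}\le CN_n^{2c-\beta/(4\chi)}\eta_n+C_\sigma N_n^{-\sigma(\kappa-1)/(2\kappa)}.
$$
Our choices give $2c-\beta/(4\chi)\le-1-2\beta(\kappa-1)$. Choose $\sigma$ with $\sigma(\kappa-1)/(2\kappa)\ge2\kappa\beta+1$; this determines $q$. Then
$$
N_{n+1}^{\beta'}\eta_{n+1}\le CN_n^{-1}\big(N_n^{\beta'}\eta_n+1\big)\qquad(0\le\beta'\le2\beta).\tag{4.7}
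$$
With $\beta'=\beta$ and $N_0$ large, this completes the induction.

**The limit.** By (4.5), $u_n$, $\Phi_n$ and $A_n$ converge in $\|\cdot\|_{\beta/2}$. The limits satisfy both equations on $\mathcal C=\bigcap_n\mathcal C_n$. The measure removed from a $\xi$-line is at most $C\sum_nN_n^{-1}\le C/N_0$. So we may take $a=1/(6\beta)$. At $\theta=0$ we have $\mathcal F(0)=0$, so all the corrections $v$ vanish there.

**Smooth data.** Keep the same sequences. Suppose that $\eta_n=O(N_n^{-\tilde\beta})$ for an even $\tilde\beta\ge\beta$. By (4.6), $M_n(\tilde\beta/2)$ is bounded. The derivation of (4.7) therefore applies with $\tilde\beta$ in place of $\beta$, with a larger $\sigma$ and a larger constant. Since $C/N_n\to0$, it shows that $\eta_n=O(N_n^{-2\tilde\beta})$. Thus $\eta_n$ decays faster than every power of $N_n$, and (4.6) bounds all the norms. ∎

## 5. Conserved quantities

In this section (1.3) is not needed. Let $A(\zeta)$ be a complex-linear Hermitian operator defined on $\mathcal P$, with $\|A\|_{s_*}$ so small that Proposition 3 applies to
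$$
K=i\alpha\cdot\partial_\varphi+\xi H+A.
$$
Let $U(t,\varphi)$ be the unitary propagator of
$$
iv_t+\big(\xi H+A(\varphi+\alpha t)\big)v=0.\tag{5.1}
$$
It is related to $K$ by
$$
(e^{itK}w)(\varphi+\alpha t)=U(t,\varphi)w(\varphi).\tag{5.2}
$$
We write $\mathbf H^\sigma=H^\sigma(\mathbb T^{\nu+d})$.

**Proposition 8.** *For every integer $r>\nu$ there is $s_1=s_1(d,\nu,\tau,r)$ such that, if $|V|_{s_1}+\|A\|_{s_1}<\infty$, the following hold for every $\theta$.*

1. *For every $\alpha\in\mathcal D$ and almost every $\xi$, $\ \sup_{t,\varphi}\|U(t,\varphi)\|_{H^r\to H^r}<\infty$.*
2. *For almost every $(\xi,\alpha)$ with $\alpha\in\mathcal D$, there are eigenfunctions $\psi_n\in\mathbf H^r$ of $K$ such that $(\psi_n(\varphi))_n$ is an orthonormal basis of $L^2(\mathbb T^d)$ for every $\varphi$.*

*The exceptional null sets do not depend on $r$.*

For Hermitian $K$ and $J$, define
$$
\mathcal A_T(K,J)=\frac1T\int_0^Te^{itK}Je^{-itK}dt,\qquad\Delta_T(K,J)=\mathcal A_{2T}(K,J)-\mathcal A_T(K,J).
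$$
The next lemma replaces the second Melnikov conditions. It assumes nothing about eigenvalue gaps or their dependence on the parameter.

**Lemma 9.** *For Hermitian $n\times n$ matrices $K,J$ and $T>0$,*
$$
\int_{\mathbb R}\|\Delta_T(K+xJ,J)\|^2dx\le\frac{Cn^2\|J\|}{T},
$$
*where $C$ is an absolute constant.*

*Proof.* Use an eigenbasis of $K+xJ$, with eigenvalues $E_1,\dots,E_n$, and put $y_{km}=T(E_k-E_m)$. The entries of $\Delta_T$ are $\phi(y_{km})J_{km}$, where
$$
\phi(y)=\frac{(e^{iy}-1)^2}{2iy},\qquad\phi(0)=0,\qquad|\phi(y)|^2\le C\,\frac{\arctan y}{y}.
$$
Put $\mathbf K=K\otimes1-1\otimes K$ and $\mathbf J=J\otimes1-1\otimes J$. Let $g(E)=\arctan(TE)$ and
$$
\Theta(x)=\operatorname{Tr}\big(\mathbf J\,g(\mathbf K+x\mathbf J)\big).
$$
Then $|\Theta|\le\pi n^2\|J\|$.

The formula for the derivative of a matrix function [Bh, §V.3] gives, in an eigenbasis of $\mathbf K+x\mathbf J$ with eigenvalues $\mathbf E_\mathbf k$,
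$$
\Theta'(x)=\sum_{\mathbf k,\mathbf m}\frac{g(\mathbf E_\mathbf k)-g(\mathbf E_\mathbf m)}{\mathbf E_\mathbf k-\mathbf E_\mathbf m}\,|\mathbf J_{\mathbf k\mathbf m}|^2 .
$$
The quotient means $g'$ when the two eigenvalues coincide. Every term is nonnegative.

Use the product eigenbasis and keep only the terms $\mathbf k=(k,m)$, $\mathbf m=(m,m)$ with $k\ne m$. For these, $\mathbf E_\mathbf k=E_k-E_m$, $\mathbf E_\mathbf m=0$ and $\mathbf J_{\mathbf k\mathbf m}=J_{km}$. Hence
$$
\Theta'(x)\ge T\sum_{k\ne m}\frac{\arctan y_{km}}{y_{km}}|J_{km}|^2\ge\frac TC\,\|\Delta_T(K+xJ,J)\|^2 .
$$
Integrate in $x$. ∎

*Proof of Proposition 8.* Write $\zeta_0=\xi$ and $\zeta_m=\alpha_m$ for $1\le m\le\nu$. Fix $m\in\{0,\dots,\nu\}$ and put $J=\partial K/\partial\zeta_m$. Then
$$
J=L_m+(\text{an operator of finite }|\cdot|_{s_1}\text{-norm}),\qquad L_0=Q(j),\quad L_m=-l_m\ \ (m\ge1).
$$
Let $\delta=1/(20(b+1))$. From now on $T\in\{1,2,4,\dots\}$, and $\Lambda=\Lambda(0,T^{2\delta})$.

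**Step 1. The exceptional set.**

We have $\#\Lambda\le CT^{2\delta b}$ and $\|J_\Lambda\|\le CT^{4\delta}$. Freeze all parameters except $\zeta_m$, and divide its range into $O(T^{3/5})$ intervals of length at most $T^{-3/5}$.

On each interval, replace $K_\Lambda$ by its first-order Taylor polynomial at the left endpoint, and $J_\Lambda$ by its value there. The errors are $O(T^{-6/5})$ and $O(T^{-3/5})$. By Duhamel's formula, $\Delta_T(K_\Lambda,J_\Lambda)$ changes by $O(T^{4\delta-1/5})$. Lemma 9 on each interval gives
$$
\int\|\Delta_T(K_\Lambda,J_\Lambda)\|^2d\zeta_m\le CT^{3/5}\,T^{4\delta(b+1)-1}+CT^{8\delta-2/5}\le CT^{-1/5}.
$$
So the Borel function $\sum_TT^{1/10}\|\Delta_T(K_\Lambda,J_\Lambda)\|^2$ is integrable on every $\zeta_m$-line. At almost every point of each such line,
$$
\|\Delta_T(K_\Lambda,J_\Lambda)\|\le C(\zeta)\,T^{-1/20}\qquad\text{for all }T.\tag{5.3}
$$
In particular, (5.3) holds with $m=0$ for every $(\theta,\alpha)$ and almost every $\xi$. By Fubini's theorem, for every $\theta$ it holds with all $m$ for almost every $(\xi,\alpha)$.

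We now fix a parameter with $\alpha\in\mathcal D$ at which (5.3) holds. Constants may depend on it. The index $s_1$ is chosen so that the finitely many uses of Corollary 4 below are justified.

**Step 2. Passage to infinite volume.**

Let $\sigma=5/\delta$. By Corollary 4, for $|t|\le2T$ the norm of $e^{itK}$ on $\mathbf H^\sigma$ and on $\mathbf H^{\sigma+2}$ is at most $CT$. Since $1_\Lambda K1_{\Lambda^c}$ is uniformly bounded, Duhamel's formula gives
$$
\|e^{itK}w-e^{itK_\Lambda}1_\Lambda w\|\le CT^{2-2\delta\sigma}\|w\|_{\mathbf H^\sigma}\qquad(|t|\le2T).
$$
Let $\langle k\rangle\le T^\delta$. Apply this estimate to $w=e_k$ and to $w=Je^{-itK}e_k$. The latter has $\mathbf H^\sigma$-norm at most $CT^{1+\delta(\sigma+2)}$. Using also $\|1_\Lambda J\|\le CT^{4\delta}$, we get
$$
\|e^{itK}Je^{-itK}e_k-e^{itK_\Lambda}J_\Lambda e^{-itK_\Lambda}e_k\|\le CT^{4-\delta\sigma}=CT^{-1}.
$$
Together with (5.3), this gives
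$$
\|\Delta_T(K,J)e_k\|\le CT^{-1/20}\qquad\text{if }\langle k\rangle\le T^\delta.\tag{5.4}
$$

**Step 3. Convergence of the averages.**

Put $Y_T=\mathcal A_T(K,J)-J$. A translation in $l$ changes $K$ and $J$ by scalars, so $Y_T$ commutes with these translations.

Let $\rho=2r+b$. The matrix $Y_T$ is the average of $e^{itK}[J,e^{-itK}]$ over $[0,T]$. For $k=(l,j)$ we have
$$
|L_m(k')-L_m(k)|\le C\langle j\rangle\langle k'-k\rangle^2.
$$
Corollary 4 gives $|e^{itK}|_{2\rho+2}\le C\langle t\rangle^{\delta/4}$. Therefore
$$
|(Y_T)_{k'k}|\le CT^{\delta/2}\langle j\rangle\langle k'-k\rangle^{-2\rho}.\tag{5.5}
$$

Let $T_j$ be the least $T$ with $T^\delta\ge\langle j\rangle$. For $T\ge T_j$, translation in $l$ and (5.4) bound the entries in column $k$ of $Y_{2T}-Y_T=\Delta_T(K,J)$ by $CT^{-1/20}$. Taking the geometric mean with (5.5) gives
$$
|(Y_{2T}-Y_T)_{k'k}|\le CT^{-1/50}\langle j\rangle^{1/2}\langle k'-k\rangle^{-\rho}\qquad(T\ge T_j).
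$$
This is summable over dyadic $T$. Use (5.5) for $T\le T_j$. It follows that $Y_T$ converges entrywise to a matrix $Y_\infty$, and that
$$
|(Y_T)_{k'k}|\le C\langle j\rangle^{3/2}\langle k'-k\rangle^{-\rho}\qquad\text{for all }T\le\infty.
$$
By dominated convergence, $Y_Tw\to Y_\infty w$ in $L^2$ for $w\in\mathbf H^2$. Put $\Gamma_m=J+Y_\infty$. Then
$$
\Gamma_m=L_m+Z_m(\varphi),\qquad|Z_m\langle j\rangle^{-3/2}|_{2r}<\infty.\tag{5.6}
$$

For fixed $t$ and $w\in\mathbf H^2$,
$$
e^{itK}\mathcal A_T(K,J)e^{-itK}w-\mathcal A_T(K,J)w=\frac1T\Big(\int_T^{T+t}-\int_0^t\Big)e^{it'K}Je^{-it'K}w\,dt'.
$$
By Corollary 4 the right side is $O(T^{\delta/4-1})$ in $L^2$. Hence $\Gamma_m$ commutes with $e^{itK}$ on $\mathbf H^2$. By (5.6) and Corollary 4, $\Gamma_m^r$ then commutes with $e^{itK}$ on $\mathbf H^{2r}$.

**Step 4. Bounded Sobolev norms.**

Take $m=0$, so that $\Gamma_0(\varphi)=-\Delta+Z_0(\varphi)$. By (5.6), $Z_0(\varphi)$ maps $H^{s+3/2}$ to $H^s$ for $0\le s\le2r$, and is norm-continuous in $\varphi$. Thus $\Gamma_0(\varphi)^r-(-\Delta)^r$ maps $H^{2r-1/2}$ to $L^2$. By interpolation,
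$$
\|\Gamma_0(\varphi)^rw\|+\|w\|\asymp\|w\|_{H^{2r}}\qquad\text{uniformly in }\varphi.
$$
Let $w$ be a trigonometric polynomial in $x$. By Step 3 and (5.2),
$$
\Gamma_0(\varphi+\alpha t)^r\,U(t,\varphi)w=U(t,\varphi)\,\Gamma_0(\varphi)^rw .
$$
This holds for almost every $\varphi$, and then for all $\varphi$ by continuity. Since $U$ is unitary on $L^2$, it is uniformly bounded on $H^{2r}$. Interpolation gives assertion 1.

**Step 5. Reducibility.**

Assume (5.3) for all $m$. Consider the weight $\varpi(k)=\langle l\rangle+\langle j\rangle^2$, which satisfies $\varpi(k+n)\le\varpi(k)\langle n\rangle^2$. In the scale of spaces defined by powers of $\varpi$, each $L_m$ has order $1$. By (5.6), each $Z_m$ has order $3/4$. Also $1+\sum_m|L_m|^r\asymp\varpi^r$. By interpolation,
$$
\|w\|_{\mathbf H^r}\le C\|\varpi^rw\|\le C\Big(\|w\|+\sum_{m=0}^\nu\|\Gamma_m^rw\|\Big)\qquad(w\in\mathbf H^{2r}).
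$$
The right side is conserved by $e^{itK}$. So for $w=e^{ij\cdot x}$, the orbit $\{e^{itK}w\}$ is bounded in $\mathbf H^r$. It is therefore relatively compact in $\mathcal X=C(\mathbb T^\nu;L^2(\mathbb T^d))$.

By (5.2), $e^{itK}$ is a strongly continuous group of isometries of $\mathcal X$. Hence $t\mapsto e^{itK}w$ is almost periodic in $\mathcal X$. By the Bochner–Fejér approximation theorem [LZ], $w$ lies in the closed span in $\mathcal X$ of the means
$$
w_E=\lim_{T\to\infty}\frac1T\int_0^Te^{it(K-E)}w\,dt,
$$
of which at most countably many are nonzero. Each $w_E$ lies in $\mathbf H^r$ and satisfies $Kw_E=Ew_E$. Letting $j$ vary, we obtain countably many eigenfunctions whose values at each $\varphi$ span a dense subspace of $L^2(\mathbb T^d)$.

Multiplication by $e^{il\cdot\varphi}$ shifts an eigenvalue by $-\alpha\cdot l$ and does not change these spans. So we may assume that any two of the eigenvalues are either equal or incongruent modulo $\alpha\cdot\mathbb Z^\nu$.

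For two such eigenfunctions, with eigenvalues $E$ and $E'$, let $g(\varphi)=\langle\psi(\varphi),\psi'(\varphi)\rangle_{L^2}$. By (5.2), $g(\varphi+\alpha t)=e^{-i(E-E')t}g(\varphi)$. Comparing Fourier coefficients shows that $g$ is constant if $E=E'$, and zero otherwise. Gram–Schmidt orthonormalization with constant coefficients, for each eigenvalue separately, gives assertion 2. ∎

## 6. Proofs of the theorems, and necessity of (1.3)

**Proof of Theorem 1.** Take $s_1\ge\max(s_*,r+1)$ as in Proposition 8 and apply Proposition 7. Return to the variables $\varepsilon=\varepsilon_0\theta$ and $\lambda=1/\xi$. This gives the map $u$, the set $\mathcal C$ and assertion (a).

On $\mathcal C$ we have $\Phi^\top\mathcal L(u)\Phi=K_0+A$. So the substitution $h(t)=\Phi(\varphi+\omega t)v(\lambda t)$ transforms (1.2) into (5.1). That is,
$$
S(t,\varphi)=\Phi(\varphi+\omega t)\,U(\lambda t,\varphi)\,\Phi(\varphi)^{-1}.
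$$
The operators $\Phi(\varphi)^{\pm1}$ are $C\varepsilon_0^a$-close to the identity on $L^2$ and on $H^r$. Unitarity of $U$ gives (b), and Proposition 8(1) gives (c).

For (d), let $K\psi_n=E_n\psi_n$ be given by Proposition 8(2). By (5.2),
$$
U(t,\varphi)\psi_n(\varphi)=e^{iE_nt}\psi_n(\varphi+\alpha t).
$$
Take $\Psi(\varphi)z=\Phi(\varphi)\sum_nz_n\psi_n(\varphi)$ and $\Omega_n=\lambda E_n$. Truncating the sum shows that every $L^2$ solution is a uniform limit of quasi-periodic ones.

Assertion (e) follows from the last sentences of Propositions 7 and 8. ∎

**Proof of Theorem 2.** Apply Proposition 8 with $A=\varepsilon\xi V_1$, and argue as above with $\Phi=1$. The functions $e^{il\cdot\varphi}\psi_n$ form an orthogonal basis of $L^2(\mathbb T^{\nu+d})$ consisting of eigenfunctions of the Floquet operator $\lambda K$. ∎

**Necessity of (1.3).** Suppose first that $H\psi=0$ for some real $\psi\ne0$. Take $f=\psi(x)$. For $\varepsilon\neq0$, the quantity $\int u\psi\,dx$ grows linearly in $t$, so there is no quasi-periodic solution.

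Suppose next that $\mu\ne0$ and $-\mu$ are both eigenvalues, with real eigenfunctions $\psi$ and $\psi'$. By unique continuation, $\psi\psi'\not\equiv0$. Choose a smooth real $g$ with $\int g\psi\psi'\,dx\ne0$, and take $F=\frac12g(x)\operatorname{Re}(u^2)$, so that $f=g\bar u$. In the variables $(h,\bar h)$, equation (1.2) is autonomous, with generator
$$
i\begin{pmatrix}H&-\varepsilon g\\ \varepsilon g&-H\end{pmatrix}.
$$
At $\varepsilon=0$, the matrix has the semisimple eigenvalue $\mu$, with eigenspace $\ker(H-\mu)\oplus\ker(H+\mu)$. The compression of the perturbation to this space is skew-Hermitian and nonzero. By first-order perturbation theory, the matrix has a non-real eigenvalue for all small $\varepsilon\ne0$. The linearized flow is then unbounded for every $\omega$, so (b) fails.
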